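\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\sl Between Jacobowitz and K\"all\'en: Optimal regularity of isometric embeddings at the critical order two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $C^{2,\alpha}$ Riemannian metric on a closed manifold has a $C^{2,\alpha}$ isometric embedding in a Euclidean space (Jacobowitz). A $C^2$ metric has one of class $C^{1,\alpha}$ for every $\alpha<1$ (K\"all\'en). We determine the regularity between these two theorems, in terms of the modulus of continuity $\varpi$ of the second derivatives of the metric. The square Dini condition $\int_0^1\varpi(s)^2s^{-1}\dd s<\infty$ gives a $C^2$ embedding. With no condition on $\varpi$, every $C^{1,1}$ metric has an isometric embedding whose differential has modulus $t(\ln(1/t))^{1/4}$. In dimensions $n\ge4$ we prove lower bounds that match up to powers of $\ln\ln(1/t)$. In these dimensions the exponent $1/4$ is therefore optimal, and the moduli $(\ln(1/t))^{-\lambda}$ guarantee a $C^2$ embedding exactly when $\lambda>1/2$.
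\end{abstract}

\tableofcontents

\section{Introduction}

The isometric embedding problem asks for an embedding $u$ of a Riemannian manifold $(M,g)$ into some $\R^q$ such that
\[
(u^*e)_{ab}:=\partial_au\cdot\partial_bu=g_{ab}.
\]
Nash solved it in the class $C^1$ for continuous metrics \cite{Nash1}, and in the class $C^k$ for $C^k$ metrics with $k\ge3$ \cite{Nash2}. Using Moser's analytic smoothing \cite{Moser}, Jacobowitz \cite{Jac} extended the second theorem to the H\"older classes $C^{2,\alpha}$, $0<\alpha<1$. G\"unther \cite{Gun} later found an elliptic proof. Below order two a different law holds. K\"all\'en \cite{Kal} proved that a $C^\beta$ metric, $0<\beta\le2$, has a $C^{1,\alpha}$ isometric embedding for every $\alpha<\beta/2$.

Order two is the common endpoint of these scales, and neither method reaches it; see the surveys \cite{Gro,DL}. Recent work on $C^{1,\alpha}$ solutions with $\alpha<1$ includes Mart\'inez \cite{Mar} and, for surfaces in $\R^4$, Lewicka \cite{Lew}. Cheng \cite{Che} constructed smooth complete metrics of bounded curvature with no isometric immersion of bounded mean curvature. In the Weyl problem, second derivative estimates are known under a Dini condition on $D^2g$; see Lu \cite{Lu}. These results leave the following questions about the endpoint.

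\begin{itemize}
\item \textit{Which integrability condition on the modulus of $D^2g$ can replace H\"older continuity in Jacobowitz's theorem?}
\item \textit{Under that condition, how much of the modulus does the embedding retain?}
\item \textit{Without it, for instance for a general $C^2$ metric, how far from Lipschitz must the differential of the embedding be?}
\end{itemize}

Our approach comes from KAM theory. Tong and Li \cite{TL} ran the analytic smoothing scheme of Moser and Salamon \cite{Sal} at its critical integer order. They proved the Jackson approximation theorem for a general modulus $\varpi$, so that the correction at scale $r$ has normalized size $\varpi(r)$. The sum of these sizes over dyadic scales is a Dini integral, and its tail controls the regularity of the limit. Applied directly to isometric embeddings, this idea leads to the condition $\int_0^1\varpi(s)s^{-1}\dd s<\infty$. That condition is not the right one, and three further ingredients are needed.

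First, Nash's right inverse of the linearized equation is algebraic. The second derivatives of the corrections can therefore be summed by parts, as in Young's integral \cite{You}, and $\varpi$ is replaced by $\varpi^2$.

Second, the new integral may still diverge. We then insert, at rare scales, a corrugation in the spirit of \cite{Nash1,Kal} that makes the second fundamental form large. If it has size $\Lambda$, the iteration can continue until the sum of the $\varpi(r)^2$ reaches order $\Lambda^4$. This is the origin of the exponent $1/4$.

Third, we must show that the same sum accumulates for \emph{every} solution. We follow the strategy of Burago and Kleiner \cite{BK} and McMullen \cite{McM} for the Jacobian equation, extended to sums of Jacobians by Tak\'a\v{c} \cite{Tak}: a bounded quantity is forced to grow along nested thin regions. Our metric must keep bounded second derivatives during this process. We arrange this by a lamination, as in the counterexamples to $L^1$ inequalities of \cite{Orn,CFM}. The directions of lamination are the zeros of a nonnegative quartic of Choi and Lam \cite{CL}.

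Section \ref{s2} states the Main Theorem. Section \ref{s3} applies it to $C^{1,1}$ and logarithmic H\"older metrics, and describes the metric used for the lower bounds. The Main Theorem is proved in Section \ref{s4}, and the results of Section \ref{s3} in Section \ref{s5}. Two analytic lemmas are proved in the Appendix.

\section{Statement of results}\label{s2}

\subsection{Moduli of continuity}

We write $\osc(F,t)=\sup_{|x-y|\le t}|F(x)-F(y)|$. On a closed smooth manifold, derivatives and oscillations are taken in a fixed finite atlas.

\begin{definition}
A \emph{modulus} is a nondecreasing function $\varpi:(0,\infty)\to(0,1]$ such that $t^{-1/2}\varpi(t)$ is nonincreasing. A function $f$ belongs to $C^{2,\varpi}$ if $f$, $Df$, $D^2f$ are bounded and $\osc(D^2f,t)\le C\varpi(t)$.
\end{definition}

We allow $\varpi(0+)>0$. In that case $C^{2,\varpi}$ is understood to be $C^{1,1}$.

\begin{remark}
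The condition on $t^{-1/2}\varpi$ costs nothing near the endpoint. Any nondecreasing $\varpi_0$ with values in $(0,1]$ is dominated by the modulus $\varpi(t)=\sup_{s\ge t}(t/s)^{1/2}\varpi_0(s)$. Since $\varpi(t)^2\le t\int_t^\infty\varpi_0(s)^2s^{-2}\dd s$, condition \eqref{H} below passes from $\varpi_0$ to $\varpi$.
\end{remark}

\subsection{Jackson type approximation}

The following lemma is a form of the approximation theorem of \cite{TL} at order two. A short proof is given in Section \ref{appJ}.

\begin{lemma}\label{jackson}
There are convolution operators $S_r$, $0<r\le1$, which send bounded real functions on $\R^m$ to real entire functions, such that for $f\in C^{2,\varpi}(\R^m)$
\begin{align}
|S_{r/2}f-S_rf|&\le Cr^2\varpi(r)&&\text{on }|\im x|\le r,\label{J1}\\
|D^2S_sf-D^2S_rf|&\le C\varpi(r)&&\text{on }|\im x|\le s,\text{ for } s\le r.\label{J2}
\end{align}
Moreover $S_rf\to f$ uniformly on $\R^m$ as $r\to0$.
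\end{lemma}

\subsection{Isometric embeddings at the critical order and their remaining regularity}

The relevant integrability condition is the \emph{square Dini condition}
\begin{equation}\label{H}
\int_0^1\frac{\varpi(s)^2}{s}\dd s<\infty.\tag{H}
\end{equation}

\begin{theorem}[Main Theorem]\label{main}
Let $M$ be a closed smooth manifold of dimension $n$, and let $\varpi$ be a modulus.

\smallskip\noindent
(Part I) Every metric of class $C^{2,\varpi}$ on $M$ has an isometric embedding $u:M\to\R^q$, with $q$ depending only on $n$, such that for $0<t\le1$
\begin{equation}\label{U1}
\osc(Du,t)\le Ct\Big(1+\int_t^1\frac{\varpi(s)^2}{s}\dd s\Big)^{1/4}.
\end{equation}
If \eqref{H} holds, then $u$ is of class $C^2$ and
\begin{equation}\label{U2}
\osc(D^2u,t)\le C\Big(\varpi(t)+\int_0^t\frac{\varpi(s)^2}{s}\dd s\Big).
\end{equation}

\noindent
(Part II) If $n\ge4$, there is a metric of class $C^{2,\varpi}$ on $M$ with the following property. Every $C^1$ isometric immersion $u$ into any Euclidean space satisfies, for all small $t$,
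\begin{equation}\label{L1}
\int_t^{1/20}\frac{\varpi(s)^2}{s\ln\ln(1/s)}\dd s\le C\Big(1+\frac{\osc(Du,t)}{t}\Big)^4.
\end{equation}
If $u$ is of class $C^2$, then also
\begin{equation}\label{L2}
\int_0^t\frac{\varpi(s)^2}{s\ln\ln(1/s)}\dd s\le C_u\Big(\osc(D^2u,t)+\varpi(t)+\frac1{\ln(1/t)}\Big).
\end{equation}
\end{theorem}

We add three comments.
\begin{itemize}
\item[(C1)] For $\varpi(t)=t^\alpha$ near $0$, with $\alpha\le1/2$, estimate \eqref{U2} recovers Jacobowitz's theorem. Condition \eqref{H} is strictly weaker than the Dini condition.
\item[(C2)] The integrals in the two parts differ by the factor $\ln\ln(1/s)$. This does not affect the exponents in Section \ref{s3}. We do not decide whether the factor can be removed, and we do not optimize $q$.
\item[(C3)] Part II uses a nonnegative quartic that is not a sum of squares. By Hilbert's theorem this requires four variables. Part I holds in every dimension, but we do not know whether its exponents are optimal for $n=2,3$.
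\end{itemize}

\section{Applications}\label{s3}

In the next two theorems $M$ is closed and $t$ is small.

\subsection{Metrics of class $C^{1,1}$ and $C^2$}

\begin{theorem}\label{A1}
Every $C^{1,1}$ metric on $M$ has an isometric embedding with
\[
\osc(Du,t)\le Ct\,(\ln(1/t))^{1/4}.
\]
If $n\ge4$, there is a $C^2$ metric on $M$ for which no isometric immersion into a Euclidean space satisfies such a bound with an exponent smaller than $1/4$.
\end{theorem}

\subsection{Logarithmic H\"older metrics}

For $\lambda>0$, let $\varpi_\lambda$ be a modulus comparable to $(\ln(1/t))^{-\lambda}$ near $0$.

\begin{theorem}\label{A2}
Every metric of class $C^{2,\varpi_\lambda}$ on $M$ has an isometric embedding with
\[
\begin{array}{ll}
\osc(D^2u,t)\le C(\ln(1/t))^{-\lambda}&\text{if }\lambda\ge1,\\[2pt]
\osc(D^2u,t)\le C(\ln(1/t))^{1-2\lambda}&\text{if }1/2<\lambda<1,\\[2pt]
\osc(Du,t)\le Ct\,(\ln\ln(1/t))^{1/4}&\text{if }\lambda=1/2,\\[2pt]
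\osc(Du,t)\le Ct\,(\ln(1/t))^{(1-2\lambda)/4}&\text{if }0<\lambda<1/2.
\end{array}
\]
If $n\ge4$, none of the three powers of $\ln(1/t)$ can be lowered. Moreover, all metrics of the class then have $C^2$ isometric embeddings if and only if $\lambda>1/2$.
\end{theorem}

\subsection{An explicit metric}\label{ex}

We now define the metric of Part II on $\R^4$. The Choi--Lam quartic
\[
Q(\eta)=\eta_4^4+\eta_1^2\eta_2^2+\eta_2^2\eta_3^2+\eta_3^2\eta_1^2-4\eta_1\eta_2\eta_3\eta_4
\]
is nonnegative by the arithmetic--geometric mean inequality. It vanishes at $\zeta_i=e_i$ for $i=1,2,3$, and at the orthonormal basis $\zeta_4,\dots,\zeta_7$ given by
\[
\tfrac12(1,1,1,1),\quad\tfrac12(1,-1,-1,1),\quad\tfrac12(-1,1,-1,1),\quad\tfrac12(-1,-1,1,1).
\]
With $s_i=-1$ for $i\le3$ and $s_i=1$ for $i\ge4$, we thus have
\begin{equation}\label{rel}
e_4\otimes e_4=\sum_{i=1}^7s_i\,\zeta_i\otimes\zeta_i,\qquad\text{although } Q(e_4)=1.
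\end{equation}
Relations of this kind obstruct representations as sums of squares; see \cite{Ble}. Here \eqref{rel} lets us cancel the Hessian of a wave in the direction $e_4$ by waves in directions where $Q$ vanishes.

Fix smooth $2\pi$-periodic functions $p_1,p_2,p_3$ with the following properties: $p_1^2$ has mean $1$; $0\le p_2\le1$; $p_2=1$ where $p_1\neq0$; and $p_3''=1$ where $p_2\ne0$. Fix $\psi_7,\chi_7\in C_c^\infty(B_1)$ with $\int\psi_7^2=1$, $0\le\chi_7\le1$, and $\chi_7=1$ where $\psi_7\ne0$. For a large constant $L$, set $N_7=1$ and
\[
L_l=Ll^3,\qquad N_l=L_l^2N_{l-1},\qquad\rho_l=\frac{L_l}{N_l}=\frac1{L_lN_{l-1}}\quad(l\ge8).
\]
For $j\ge1$ put $\delta_j=\varpi(1/N_{8j+8})$. If $l=8j$, define
\[
\psi_l=\psi_{l-1},\qquad\chi_l=\chi_{l-1},\qquad\phi_l=\delta_jN_l^{-2}\chi_{l-1}\cos(N_lx_4).
\]
If $l=8j+i$ with $1\le i\le7$, define
\begin{gather*}
\psi_l=\psi_{l-1}\,p_1(N_l\zeta_i\cdot x),\qquad\chi_l=\chi_{l-1}\,p_2(N_l\zeta_i\cdot x),\\
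\phi_l=s_i\delta_jN_l^{-2}\chi_{l-1}\cos(N_{8j}x_4)\,p_3(N_l\zeta_i\cdot x).
\end{gather*}
Put $w_l=\psi_l^2$, and note that $\chi_l=1$ where $w_l>0$. The metric is
\begin{equation}\label{metric}
g=e+\phi\,\mathrm{d}x_1^2,\qquad\phi=\sum_{l\ge8}\phi_l.
\end{equation}

\begin{proposition}\label{prop}
If $L$ is large, then $|\phi|\le1/2$ and $\phi\in C^{2,\varpi}$. For all $l$ and for $p\le2$,
\begin{gather}
\tfrac12\le\int w_l\le2,\qquad\|D^p\psi_l\|_2+\|D^pw_l\|_1\le CN_l^p,\label{wb}\\
\Big|D^2\sum_{l'<l}\phi_{l'}\Big|\le C,\qquad\Big|D^3\sum_{l'<l}\phi_{l'}\Big|\le CN_{l-1},\qquad\Big|\sum_{l'>l}\phi_{l'}\Big|\le CN_{l+1}^{-2}.\label{pb}
\end{gather}
\end{proposition}

We shall repeatedly use the following consequence of one integration by parts. If $p$ is a periodic function of mean zero, $|\xi|=1$, and $F$ is Lipschitz with compact support, then
\begin{equation}\label{ibp}
\Big|\int F(x)\,p(N\xi\cdot x)\dd x\Big|\le C_pN^{-1}\|DF\|_1.
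\end{equation}

\section{Proof of Main Theorem \ref{main}}\label{s4}

\subsection{The embedding and its remaining regularity}

Part I follows from a perturbation statement on $\R^m$.

\begin{proposition}\label{pert}
Let $g\in C^{2,\varpi}(\R^m)$ take values in the symmetric matrices. For every sufficiently small $r_0>0$ there are a constant symmetric matrix $\Gamma=O(r_0^2)$ and a map $U\in C^1(\R^m,\R^{m(m+2)})$ such that
\[
U^*e=I+\Gamma+g-S_{r_0}g.
\]
The map $U$ has bounded differential and satisfies \eqref{U1}. Under \eqref{H} it is $C^2$ and satisfies \eqref{U2}.
\end{proposition}

To deduce Part I, take a smooth embedding $\iota:M\to\R^m$ with $m=2n+1$, scaled so that $g\ge2\iota^*e$. A tubular projection and a cutoff give a symmetric tensor $\hat g\in C^{2,\varpi}(\R^m)$ with $\iota^*\hat g=g$. Apply the proposition to $\hat g$. For small $r_0$, the smooth tensor $\iota^*(S_{r_0}\hat g-I-\Gamma)$ is positive definite. By Nash's theorem \cite{Nash2}, every smooth metric on a closed $n$-manifold is induced by a smooth embedding into $\R^{n(3n+11)/2}$. Let $u'$ be such an embedding for this tensor. Then $u=(u',U\circ\iota)$ has all the required properties.

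We now prove Proposition \ref{pert}. The dot product is extended bilinearly to complex vectors. In Steps 1--4, the constants $C$ depend only on $m$ and on the $C^{2,\varpi}$ norm of $g$. A number $\sigma>0$ is chosen small in terms of these constants, and then $r_0\le\sigma^3$ is arbitrary.

\medskip\noindent
\textbf{Step 1: Scales and stages.} Let $r_j=2^{-j}r_0$, and let $|\cdot|_j$ be the supremum norm on the strip $\Sigma_j=\{|\im x|<r_j\}$. Put
\[
\varepsilon_j=\varpi(r_j),\qquad g_j=S_{r_j}g,\qquad h_j=g_{j+1}-g_j.
\]
Then $\varepsilon_{j+1}\le\varepsilon_j\le\sqrt2\,\varepsilon_{j+1}$, and Lemma \ref{jackson} gives
\begin{equation}\label{hj}
|h_j|_j\le C\varepsilon_jr_j^2,\qquad|D^2(g_j-g_i)|_j\le C\varepsilon_i\quad(i\le j).
\end{equation}
Let $\Lambda_k=\sigma^{-2k-1}$ and $J_0=0$. Define $J_{k+1}\le\infty$ as the largest index such that
\begin{equation}\label{stage}
\sum_{J_k\le j<J_{k+1}}\varepsilon_j^2\le\sigma^2\Lambda_k^4.
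\end{equation}
The indices in this sum form \emph{stage $k$}. If $J_{k+1}=\infty$, there are no further stages. Since $\varepsilon_j\le1$, each stage has at least $\sigma^{-2}-1$ indices. Hence, for small $\sigma$,
\begin{equation}\label{decay}
\Lambda_{k+1}r_{J_{k+1}}\le\tfrac12\Lambda_kr_{J_k},\qquad\Lambda_kr_{J_k}\le2^{-k}\sigma^2.
\end{equation}

Let $f:\R^m\to\R^{m(m+1)}$ have the components $\cos(\nu\cdot x)$ and $\sin(\nu\cdot x)$, where $\nu$ runs over the vectors $e_a+e_b$ with $a\le b$. The matrix $\gamma=f^*e=\sum\nu\otimes\nu$ is constant. So is the Gram matrix $\partial_{ab}f\cdot\partial_{cd}f=\sum\nu_a\nu_b\nu_c\nu_d$, indexed by the pairs $a\le b$ and $c\le d$. The latter is invertible, because the $\nu\otimes\nu$ form a basis of the symmetric matrices. Both identities hold for complex $x$.

Starting from $U_0(x)=(x,0)\in\R^m\times\R^{m(m+1)}$, we construct real holomorphic maps $U_j$ on $\Sigma_j$, with $U_{j+1}=U_j+v_j$. We measure their errors by
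\[
R_j=I+\Gamma_j+g_j-g_0-U_j^*e,\qquad\Gamma_j=\sum_{k:\,J_k<j}\Lambda_k^2r_{J_k}^2\,\gamma.
\]
Every correction will satisfy $\partial_aU_j\cdot v_j=0$ for all $a$. Differentiating this relation gives
\begin{equation}\label{normal}
U_{j+1}^*e=U_j^*e-2D^2U_j\cdot v_j+v_j^*e.
\end{equation}
Fix a stage, and write $J=J_k$, $J'=J_{k+1}$, $\Lambda=\Lambda_k$. We assume that at its start
\begin{equation}\label{start}
|DU_J-DU_0|_J\le\sigma,\quad|D^2U_J|_J+r_J|D^3U_J|_J\le\sigma\Lambda,\quad|R_J|_J\le\sigma\Lambda^2r_J^2.
\end{equation}
This is trivially true for $k=0$.

\medskip\noindent
\textbf{Step 2: The corrugation.} Set
\[
W(x)=\Lambda r_J^2\,\big(0,f(x/r_J)\big),\qquad P=DU_J,\qquad v_J=W-P(P^\top P)^{-1}P^\top W.
\]
Then $P^\top v_J=0$. Since $(DU_0)^\top W=0$, we have $|v_J-W|_J\le C\sigma\Lambda r_J^2$. Cauchy's estimate gives
\[
|D^p(v_J-W)|_{J+1}\le C\sigma\Lambda r_J^{2-p}\qquad(p\le3).
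\]
As $W^*e=\Lambda^2r_J^2\gamma$, formula \eqref{normal} yields
\[
R_{J+1}=R_J+h_J+2D^2U_J\cdot v_J+W^*e-v_J^*e.
\]
Therefore, on $\Sigma_{J+1}$,
\begin{equation}\label{after}
|D^2U_{J+1}-D^2W|\le C\sigma\Lambda,\quad r_{J+1}|D^3U_{J+1}|\le C\Lambda,\quad|R_{J+1}|\le C\sigma\Lambda^2r_{J+1}^2.
\end{equation}

\medskip\noindent
\textbf{Step 3: The Newton steps.} For $j>J$, let $B_j$ be the matrix with rows $\partial_aU_j$ and $\Lambda^{-1}\partial_{ab}U_j$, $a\le b$. Let $B_*$ be the matrix with rows $\partial_aU_0$ and $\Lambda^{-1}\partial_{ab}W$. It is bounded on $\Sigma_J$, and $B_*B_*^\top$ is a fixed invertible matrix. Hence there is $\theta=\theta(m)>0$ such that the linear map
\[
\mathcal E(B)d=B^\top(BB^\top)^{-1}\big(0,-\tfrac12d\big),
\]
acting on symmetric matrices $d$, is holomorphic, bounded and uniformly Lipschitz in $B$ on each ball $|B-B_*(x)|\le\theta$. Put
\[
\beta_j=\Lambda^{-2}\varepsilon_j+\sigma2^{(J-j)/2}.
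\]
By \eqref{stage} and \eqref{decay},
\begin{equation}\label{beta}
\beta_{j+1}\le\beta_j\le\sqrt2\,\beta_{j+1},\qquad\Lambda r_j\le\beta_j\le2\sigma,\qquad\sum_{J\le j<J'}\beta_j^2\le C\sigma^2.
\end{equation}
We prove by induction, for finite $j$ with $J<j\le J'$, that
\begin{equation}\label{ind}
|B_j-B_*|_j\le\theta,\quad r_j|D^3U_j|_j\le C_1\Lambda\frac{\beta_j}\sigma,\quad|R_j|_j\le C_1\Lambda^2r_j^2\frac{\beta_j^2}\sigma.
\end{equation}
For $j=J+1$ this follows from Step 2, which fixes $C_1$. Later constants may depend on $C_1$, but not on $\sigma$.

Assume \eqref{ind} up to some $j<J'$. Put $\mathcal E_j=\mathcal E(B_j)$ and
\[
v_j=\Lambda^{-1}\mathcal E_j(h_j+R_j).
\]
Then $\partial_aU_j\cdot v_j=0$ and $-2D^2U_j\cdot v_j=h_j+R_j$. By \eqref{normal}, $R_{j+1}=-v_j^*e$. Estimates \eqref{hj}, \eqref{beta} and \eqref{ind} give $|v_j|_j\le C\Lambda\beta_jr_j^2$, and hence
\begin{equation}\label{vj}
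|D^pv_j|_{j+1}\le C\Lambda\beta_jr_j^{2-p}\qquad(p\le3).
\end{equation}
It follows that
\[
|R_{j+1}|_{j+1}\le C\Lambda^2r_j^2\beta_j^2,\qquad r_{j+1}|D^3U_{j+1}|_{j+1}\le\tfrac12C_1\Lambda\frac{\beta_j}\sigma+C\Lambda\beta_j.
\]
Since $\beta_j\le\sqrt2\beta_{j+1}$ and $\sigma$ is small, the last two bounds in \eqref{ind} hold at $j+1$.

Every correction in the stage, including $v_J$, satisfies $|Dv_i|_{i+1}\le C\Lambda r_i$. Summing over this stage and the earlier ones, we get from \eqref{decay}
\begin{equation}\label{first}
|DU_{j+1}-DU_0|_{j+1}\le C\sigma^2\le\sigma.
\end{equation}
It remains to control $D^2U_{j+1}$.

\medskip\noindent
\textbf{Step 4: Summation by parts.} Let $J<i\le j$. By \eqref{beta} and \eqref{ind}, $r_i|D\mathcal E_i|_i\le C\beta_i/\sigma$. Fix $x_0\in\Sigma_{i+1}$. On the complex ball of radius $r_i/2$ around $x_0$,
\[
\big|v_i-\Lambda^{-1}\mathcal E_i(x_0)h_i\big|\le\Lambda^{-1}\big(|\mathcal E_i-\mathcal E_i(x_0)|\,|h_i|+C|R_i|\big)\le C\Lambda r_i^2\frac{\beta_i^2}\sigma.
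\]
Cauchy's estimate at $x_0$ therefore gives
\begin{equation}\label{freeze}
\big|D^2v_i-\Lambda^{-1}\mathcal E_iD^2h_i\big|_{i+1}\le C\Lambda\frac{\beta_i^2}\sigma.
\end{equation}
Put $T_i=D^2(g_{j+1}-g_i)$, so that $D^2h_i=T_i-T_{i+1}$ and $T_{j+1}=0$. For $J<i_0\le j$,
\[
\sum_{i=i_0}^j\mathcal E_iD^2h_i=\mathcal E_{i_0}T_{i_0}+\sum_{i=i_0+1}^j(\mathcal E_i-\mathcal E_{i-1})T_i.
\]
On $\Sigma_{j+1}$ we have $|T_i|\le C\Lambda^2\beta_i$ by \eqref{hj}, and $|\mathcal E_i-\mathcal E_{i-1}|\le C\beta_i$ by \eqref{vj}. Together with \eqref{freeze}, this proves
\begin{equation}\label{abel}
|D^2(U_{j+1}-U_{i_0})|_{j+1}\le C\Lambda\Big(\beta_{i_0}+\sigma^{-1}\sum_{i=i_0}^j\beta_i^2\Big)\le C\sigma\Lambda.
\end{equation}
Take $i_0=J+1$ and use \eqref{after} and \eqref{first}. We obtain $|B_{j+1}-B_*|_{j+1}\le C\sigma\le\theta$, which closes the induction.

If $J'<\infty$, then \eqref{ind} gives
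\[
|D^2U_{J'}|_{J'}+r_{J'}|D^3U_{J'}|_{J'}\le C\Lambda,\qquad|R_{J'}|_{J'}\le C\Lambda^2r_{J'}^2.
\]
Since $\Lambda_{k+1}=\sigma^{-2}\Lambda$, these bounds and \eqref{first} imply \eqref{start} for the next stage.

\medskip\noindent
\textbf{Step 5: The limit.} From now on, constants may depend on $\sigma$ and $r_0$. By \eqref{decay}, the maps $U_j-U_0$ converge in $C^1(\R^m)$, and $R_j\to0$. The limit $U$ of the $U_j$ solves the required equation with $\Gamma=\lim\Gamma_j$. We have $|\Gamma|\le2\sigma^{-2}|\gamma|r_0^2$, and $\sigma$ does not depend on $r_0$.

Let $r_{j+1}<t\le r_j$, with $j$ in stage $k$. On $\R^m$ we have $|D^2U_j|\le C\Lambda_k$. By \eqref{decay}, also $|DU-DU_j|\le C\Lambda_kr_j$. Thus $\osc(DU,t)\le C\Lambda_kt$. For $k\ge1$, the maximality of $J_k$ gives $\sigma^2\Lambda_{k-1}^4<\sum_{i\le J_k}\varepsilon_i^2$. In all cases, therefore,
\[
\Lambda_k^4\le C\Big(1+\sum_{i\le j}\varepsilon_i^2\Big)\le C\Big(1+\int_t^1\frac{\varpi(s)^2}s\dd s\Big).
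\]
This proves \eqref{U1}.

Under \eqref{H} we have $\sum\varepsilon_j^2<\infty$, so there is a last stage. In that stage $\beta_j\le C\varepsilon_j$. By \eqref{abel}, the sequence $D^2U_j$ converges uniformly. For large $j$, \eqref{abel} and \eqref{ind} give
\[
|D^2U-D^2U_j|\le C\Big(\varepsilon_j+\sum_{i\ge j}\varepsilon_i^2\Big),\qquad r_j|D^3U_j|\le C\varepsilon_j.
\]
Choosing $r_{j+1}<t\le r_j$ yields \eqref{U2}. This proves Proposition \ref{pert} and Part I.\qed

\subsection{Lower bounds for all isometric immersions}

Choose a chart of $M$ in which the metric equals the product of \eqref{metric} and a flat metric near $\overline{B_2}\times\{0\}\subset\R^4\times\R^{n-4}$. Extend the metric to $M$ by a partition of unity. An isometric immersion of $M$ restricts to one of this slice. It thus suffices to treat a $C^1$ map $u:\overline{B_2}\to\R^q$ with $u^*e=g$, where $g$ is given by \eqref{metric}. In Steps 1--4, constants depend neither on $u$ nor on $q$.

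We use Gauss's identity. For a smooth map $U$ with $G=U^*e$, direct differentiation gives, with no summation,
\begin{equation}\label{gauss}
2(\partial_{cc}U\cdot\partial_{ab}U-\partial_{ca}U\cdot\partial_{cb}U)=\partial_{ca}G_{cb}+\partial_{cb}G_{ca}-\partial_{cc}G_{ab}-\partial_{ab}G_{cc}.
\end{equation}
Let $Q_{abcd}$ be the fully symmetric coefficients of $Q$. For symmetric matrices $X,Y$ with entries in $\R^q$, and for symmetric tensor fields $G$, put
\[
A(X,Y)=\sum Q_{abcd}X_{ab}\cdot Y_{cd},\qquad A(X)=A(X,X),\qquad\mathcal LG=\sum Q_{abcd}\,\partial_{ab}G_{cd}.
\]
The form $A$ is indefinite, but it satisfies an approximate Jensen inequality on Hessians. This is the content of the next lemma, which is proved in Section \ref{appA}. We write $D_V$ for the gradient along a subspace $V$.

\begin{lemma}\label{jensen}
Let $V\subset\R^4$ be a subspace. Let $F$ be a quadratic form on real symmetric matrices which depends only on their restriction to $V\times\R^4$ and satisfies $F(\eta\otimes\eta)\ge0$ for all $\eta$. Extend $F$ to $\R^q$-valued matrices by summing over components. Let $\mu$ be a probability measure supported in $V\cap\overline{B_\rho}$. Suppose that $U$ is smooth, $\psi\in C_c^\infty$, and
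\[
|D^2U|\le C_0K,\qquad\|\psi\|_2\le C_0,\qquad\|D_V\psi\|_2\le C_0\kappa,\qquad\kappa\rho\le1.
\]
Then, with $C$ depending only on $F$ and $C_0$,
\[
\int\psi^2F(D^2(\mu*U))\le\int\psi^2F(D^2U)+CK^2\kappa\rho.
\]
\end{lemma}

\noindent
\textbf{Step 1: An almost monotone quantity.} Fix a small $t$ and put $K=1+\osc(Du,t)/t$. Then $\osc(Du,s)\le2Ks$ for $s\ge t$. Fix $\ell\ge8$ with $\rho_{\ell+1}\ge t$.

We define even probability measures $\mu_l$ supported in $\overline{B_{\rho_l}}$.
\begin{itemize}
\item If $l=8j$, let $\mu_l=\mu_l^0*\mu_l^0$, where $\mu_l^0$ is the standard mollifier of radius $\rho_l/2$ on $\R^4$.
\item If $l=8j+i$ with $1\le i\le7$, let $\mu_l$ be the standard mollifier of radius $\rho_l$ on the hyperplane $\zeta_i^\perp$.
\end{itemize}
Let $u_\ell$ be the standard mollification of $u$ at radius $\rho_{\ell+1}$, and put $u_{l-1}=\mu_l*u_l$ for $8\le l\le\ell$. Each $u_l$ is smooth on $B_{3/2}$, and equals $\bar\mu*u$ for an even probability measure $\bar\mu$ supported in $\overline{B_{2\rho_{l+1}}}$. We have
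\begin{equation}\label{ul}
|D^2u_l|\le CK,\qquad|u_l^*e-g|\le CK^2\rho_{l+1}^2.
\end{equation}
For the second bound, note that $\bar\mu*g-u_l^*e$ is the covariance of $Du$ under $\bar\mu$, and that $|\bar\mu*g-g|\le C\rho_{l+1}^2$ by evenness. Define
\[
E_l=\int w_l\,\big(A(D^2u_l)+\mathcal Lg\big),\qquad\text{so that}\quad|E_l|\le CK^2.
\]
Steps 2 and 3 show that, for $8\le l\le\ell$,
\begin{equation}\label{mono}
E_l-E_{l-1}\ge
\begin{cases}
-CK^2/L_l,&l\not\equiv0\pmod 8,\\
c\,\delta_j^2/K^2-CK^2/L_l,&l=8j.
\end{cases}
\end{equation}
In both steps we use the relations $N_{l-1}\rho_l=1/(N_l\rho_l)=1/L_l$.

\medskip\noindent
\textbf{Step 2: Directions in which $Q$ vanishes.} Let $l=8j+i$ with $i\ge1$. Use orthonormal coordinates $y_0,\dots,y_3$ with $y_0=\zeta_i\cdot x$. Since $Q$ has a zero minimum at $\zeta_i$, we have $Q_{000c}=0$ for every $c$ in these coordinates. The form
\[
A'(X)=A(X)-2\sum_{a,b\ge1}Q_{00ab}\,(X_{00}\cdot X_{ab}-X_{0a}\cdot X_{0b})
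\]
therefore does not involve $X_{00}$. It also satisfies $A'(\eta\otimes\eta)=Q(\eta)$. By \eqref{gauss}, $A(D^2U)=A'(D^2U)+\mathcal N(U^*e)$, where
\[
\mathcal NG=\sum_{a,b\ge1}Q_{00ab}\,(2\partial_{0a}G_{0b}-\partial_{00}G_{ab}-\partial_{ab}G_{00}).
\]
The terms containing $\partial_{00}$ cancel in $\mathcal M=\mathcal N+\mathcal L$. Integrating by parts twice and using \eqref{wb} and \eqref{ul}, we obtain, for $l'\in\{l-1,l\}$,
\begin{equation}\label{rew}
E_{l'}=\int w_{l'}\big(A'(D^2u_{l'})+\mathcal Mg\big)+O(K^2/L_l).
\end{equation}

Let $p$ be a periodic primitive of $p_1^2-1$, and put $\tilde p=p(N_ly_0)$. Then $w_l-w_{l-1}=N_l^{-1}w_{l-1}\partial_0\tilde p$. The function $\mathcal Mg$ is a sum of terms $\partial_aH$ with $a\ge1$ and $H$ Lipschitz. For each of them,
\[
\int w_{l-1}\,\partial_0\tilde p\,\partial_aH=\int\tilde p\,(\partial_aw_{l-1}\,\partial_0H-\partial_0w_{l-1}\,\partial_aH)=O(N_{l-1}).
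\]
Hence
\begin{equation}\label{a1}
\int(w_l-w_{l-1})\,\mathcal Mg=O(1/L_l).
\end{equation}

Next, $A'(D^2u_{l-1})$ involves only the derivatives $\partial_{ac}u_{l-1}=(\partial_a\mu_l)*\partial_cu_l$ with $a\ge1$. Their full gradients are bounded by $CK/\rho_l$. Thus \eqref{ibp} gives
\begin{equation}\label{a2}
\int(w_l-w_{l-1})\,A'(D^2u_{l-1})=O(K^2/L_l).
\end{equation}
Finally, for $V=\zeta_i^\perp$ we have $\|D_V\psi_l\|_2\le CN_{l-1}$. Lemma \ref{jensen} gives
\begin{equation}\label{a3}
\int w_lA'(D^2u_{l-1})\le\int w_lA'(D^2u_l)+CK^2/L_l.
\end{equation}
Combining \eqref{rew}--\eqref{a3} proves the first case of \eqref{mono}.

\medskip\noindent
\textbf{Step 3: The direction $e_4$.} Let $l=8j$, and return to the coordinates $x$. Write $N=N_l$, $\rho=\rho_l$, $\psi=\psi_l=\psi_{l-1}$ and $w=\psi^2$. Put
\[
z=u_l-u_{l-1},\qquad v=\psi z.
\]
Since $\mu_l$ is even, $|z|\le CK\rho^2$ and $|Dz|\le CK\rho$. By \eqref{wb} at the index $l-1$,
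\begin{equation}\label{vz}
\|D^2v-\psi D^2z\|_2\le CK/L_l,\qquad\|D^2v\|_2\le CK.
\end{equation}
Using the unitary Fourier transform, define $\mathcal G\ge0$ by
\[
\mathcal G^2=\int A(D^2v)=\int Q(\eta)|\hat v(\eta)|^2\dd\eta.
\]

We first bound the increment of $E$ from below by $\mathcal G^2$. We have
\[
E_l-E_{l-1}=2\int wA(D^2u_{l-1},D^2z)+\int wA(D^2z).
\]
By \eqref{vz}, the last integral equals $\mathcal G^2+O(K^2/L_l)$. Put $u^0=\mu_l^0*u_l$, so that $u_{l-1}=\mu_l^0*u^0$. Moving one convolution to the other factor translates $w$ by at most $\rho$. Hence
\[
\int wA(D^2u_{l-1},D^2u_l)=\int wA(D^2u^0)+O(K^2/L_l).
\]
By Lemma \ref{jensen} with $V=\R^4$, the right side is at least $\int wA(D^2u_{l-1})-CK^2/L_l$. The cross term in $E_l-E_{l-1}$ is therefore at least $-CK^2/L_l$, and
\begin{equation}\label{gain}
E_l-E_{l-1}\ge\mathcal G^2-CK^2/L_l.
\end{equation}

We now bound $\mathcal G$ from below using the curvature. Let $R(X)=X_{11}\cdot X_{44}-|X_{14}|^2$, with polarization $R(X,Y)$, and put
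\[
\mathcal I=\int w\cos(Nx_4)\,R(D^2u_l).
\]
By \eqref{gauss} and \eqref{ul},
\[
\mathcal I=-\tfrac12\int w\cos(Nx_4)\,\partial_{44}\phi+O(K^2/L_l).
\]
The terms $\phi_{l'}$ with $l'<l$ contribute $O(1/L_l)$, by \eqref{pb} and \eqref{ibp}. So do those with $l'>l$, by \eqref{pb} and two integrations by parts. Where $w>0$, we have $\partial_{44}\phi_l=-\delta_j\cos(Nx_4)$. Since $\int w\ge1/2$, a further use of \eqref{ibp} gives
\begin{equation}\label{Ilow}
\mathcal I\ge\delta_j/8-CK^2/L_l.
\end{equation}

On the other hand, put $X=\psi D^2u_{l-1}$. Since $|D^3u_{l-1}|\le CK/\rho$, we have $\|X\|_2\le CK$ and $\|DX\|_2\le CK/\rho$. By \eqref{vz},
\[
\mathcal I=\int\cos(Nx_4)\big(R(X)+2R(X,D^2v)+R(D^2v)\big)+O(K^2/L_l).
\]
The first term is $O(K^2/L_l)$ by \eqref{ibp}. The second is at most
\[
C\sum_\pm\int|\eta|^2|\hat v(\eta)|\,|\hat X(\eta\pm Ne_4)|\dd\eta.
\]
Because $Q(e_4)=1$, there is $c>0$ such that $Q(\eta)\ge c|\eta|^4$ whenever $|\eta\pm Ne_4|\le cN$. This region contributes at most $CK\mathcal G$. Its complement contributes at most $C\|D^2v\|_2\|DX\|_2/N\le CK^2/L_l$.

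By \eqref{gauss}, the third term equals $\frac12N^2\int\cos(Nx_4)|\partial_1v|^2$. It is therefore bounded by
\[
N^2\int\eta_1^2\,|\hat v(\eta)|\,|\hat v(\eta+Ne_4)|\dd\eta.
\]
Expanding $Q$ at $\eta'=\eta+Ne_4/2$, we find
\[
Q(\eta)+Q(\eta+Ne_4)=2Q(\eta')+3N^2(\eta_4')^2+N^4/8\ge N^4/8.
\]
So $N^2\le C\big(Q(\eta)^{1/2}+Q(\eta+Ne_4)^{1/2}\big)$. The shift by $Ne_4$ does not change $\eta_1$. By the Cauchy--Schwarz inequality, the third term is at most $C\mathcal G\|\partial_{11}v\|_2\le CK\mathcal G$.

Comparing with \eqref{Ilow}, we obtain $\delta_j\le CK\mathcal G+CK^2/L_l$. Together with \eqref{gain}, this proves the second case of \eqref{mono}.

\medskip\noindent
\textbf{Step 4: Proof of \eqref{L1}.} Summing \eqref{mono} gives, for $7\le l_0<\ell$,
\begin{equation}\label{sum}
\sum_{l_0<8j\le\ell}\delta_j^2\le CK^2\big(E_\ell-E_{l_0}+CK^2l_0^{-2}\big).
\end{equation}
Let $I_j=[1/N_{8j+16},1/N_{8j+8}]$. We have $\ln(N_{8j+16}/N_{8j+8})\le C\ln(8j)$ and $\ln\ln N_{8j+8}\ge\ln(8j)$. Hence
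\begin{equation}\label{Ij}
\int_{I_j}\frac{\mathrm{d}s}{s\ln\ln(1/s)}\le C,\qquad\text{and}\quad\varpi\le\delta_j\ \text{ on }I_j.
\end{equation}
Take $l_0=7$, and take $\ell$ maximal with $\rho_{\ell+1}\ge t$. Then $t>1/N_{\ell+2}$. The intervals $I_j$ with $8j\le\ell$ thus cover $[t,1/N_{16}]$. The right side of \eqref{sum} is at most $CK^4$, and \eqref{L1} follows.

\medskip\noindent
\textbf{Step 5: Proof of \eqref{L2}.} Let $u\in C^2$, and let constants depend on $u$. Now $K$ stays bounded as the number $t$ of Step 1 tends to $0$. So \eqref{sum} holds for all $\ell$, with $K$ replaced by a constant. Also, \eqref{L1} forces $\varpi(0+)=0$, so $g\in C^2$.

Put $\Omega(s)=\osc(D^2u,s)+\varpi(s)$. The function $Y=A(D^2u)+\mathcal Lg$ satisfies $\osc(Y,s)\le C\Omega(s)$. Let $\tilde Y$ be its mollification at radius $\rho_{l_0+1}$. For $l_0\le l\le\ell$,
\[
\Big|E_l-\int w_l\tilde Y\Big|\le C\,\Omega(2\rho_{l_0+1}).
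\]
For $l>l_0$, \eqref{ibp} gives
\[
\Big|\int(w_l-w_{l-1})\tilde Y\Big|\le C\,\frac{N_{l-1}+\rho_{l_0+1}^{-1}}{N_l}\le\frac C{L_l}.
\]
Letting $\ell\to\infty$ in \eqref{sum}, we conclude that
\[
\sum_{8j>l_0}\delta_j^2\le C\big(\Omega(2\rho_{l_0+1})+l_0^{-2}\big).
\]
Given a small $t$, choose $l_0$ minimal with $2\rho_{l_0+1}\le t$. Then $1/N_{l_0+1}\le t\le1/N_{l_0-1}$, so $\ln(1/t)\le Cl_0^2$. The interval $(0,t]$ is covered by the $I_j$ with $8j>l_0$ and by at most three other $I_j$. By \eqref{Ij}, the latter contribute at most $C\varpi(t)^2\le C\varpi(t)$ to the integral in \eqref{L2}. This proves \eqref{L2} and completes the proof of Theorem \ref{main}.\qed

\section{Proof of other results}\label{s5}

\subsection{Proof of Theorem \ref{A1}}

The upper bound is \eqref{U1} with $\varpi\equiv1$. For the lower bound, take a modulus comparable to $1/\ln\ln(1/t)$ near $0$. The metric of Part II is then $C^2$, and \eqref{L1} gives
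\[
\osc(Du,t)\ge ct\,(\ln(1/t))^{1/4}(\ln\ln(1/t))^{-3/4}
\]
for all small $t$.\qed

\subsection{Proof of Theorem \ref{A2}}

Write $T=\ln(1/t)$. The integral in \eqref{U1} is comparable to $T^{1-2\lambda}$ for $\lambda<1/2$, and to $\ln T$ for $\lambda=1/2$. For $\lambda>1/2$, condition \eqref{H} holds, and the integral in \eqref{U2} is comparable to $T^{1-2\lambda}$. This gives the four upper bounds.

The integral in \eqref{L1} is comparable to $T^{1-2\lambda}/\ln T$ for $\lambda<1/2$, and to $\ln\ln T$ for $\lambda=1/2$. This proves optimality for $\lambda<1/2$, and it excludes $C^2$ immersions for $\lambda\le1/2$. For $1/2<\lambda<1$, the integral in \eqref{L2} is comparable to $T^{1-2\lambda}/\ln T$, which dominates $T^{-\lambda}+T^{-1}$. Hence $\osc(D^2u,t)\ge cT^{1-2\lambda}/\ln T$.

For $\lambda\ge1$, take a metric equal to $e+\phi(x_2)\,\mathrm{d}x_1^2$ near the origin of a chart, with $\phi(0)=0$ and $\phi''(x_2)=\varpi_\lambda(|x_2|)$. By approximation, \eqref{gauss} holds for $C^2$ maps in the sense of distributions. It gives $\partial_{11}u\cdot\partial_{22}u-|\partial_{12}u|^2=-\phi''/2$, and so $\osc(D^2u,t)\ge c\varpi_\lambda(t)$.\qed

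\subsection{Proof of Proposition \ref{prop}}

We first show by induction that
\[
\tfrac12\le\int w_l\le2,\qquad\|D^p\psi_l\|_2+\|D^p\chi_l\|_\infty\le C_0N_l^p\quad(p\le3).
\]
Given these bounds before the index $l$, Leibniz's rule bounds the second quantity by $(C+CC_0L_l^{-2})N_l^p$. Also, \eqref{ibp} gives $|\int w_l-\int w_{l-1}|\le CC_0L_l^{-2}$. The induction closes if we choose first $C_0$ and then $L$ large. This implies \eqref{wb}. It also gives $|D^p\phi_l|\le C\delta_jN_l^{p-2}$ for $p\le3$, where $j=[l/8]$. The last two bounds in \eqref{pb} and the bound $|\phi|\le1/2$ follow.

For $l=8j+i$ with $0\le i\le7$, define
\[
P_i=-e_4\otimes e_4+\sum_{1\le i'\le i}s_{i'}\,\zeta_{i'}\otimes\zeta_{i'},\qquad Z_l=\delta_j\cos(N_{8j}x_4)\,\chi_lP_i,
\]
and put $Z_7=0$. By \eqref{rel}, $P_7=0$. For $i\ge1$, the choice of $p_3$ gives
\[
\chi_{l-1}\,p_3''(N_l\zeta_i\cdot x)=\chi_l+O(\chi_{l-1}-\chi_l).
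\]
Hence, for every $l\ge8$,
\[
D^2\phi_l=Z_l-Z_{l-1}+O\big(\delta_j(\chi_{l-1}-\chi_l+L_l^{-2})\big).
\]
The functions $\chi_l$ decrease with $l$ and lie in $[0,1]$. The numbers $\delta_j$ also decrease. Telescoping therefore gives
\begin{equation}\label{tail}
\Big|\sum_{l\le l'\le l''}D^2\phi_{l'}\Big|\le C\delta_{[l/8]}\le C\varpi(1/N_{l+1})\qquad(l''\ge l).
\end{equation}
This proves the first bound in \eqref{pb}.

Let $1/N_{l+1}<t\le1/N_l$. By \eqref{tail}, the terms with index at least $l$ contribute at most $C\varpi(t)$ to the oscillation of $D^2\phi$ at scale $t$. For $l'<l$, we have $\delta_{[l'/8]}\le\varpi(1/N_{l'+1})\le\varpi(t)/(tN_{l'+1})$. The earlier terms therefore contribute at most
\[
Ct\sum_{l'<l}\delta_{[l'/8]}N_{l'}\le C\varpi(t)\sum_{l'}L_{l'+1}^{-2}\le C\varpi(t).
\]
For $t>1/N_8$, use \eqref{tail} with $l=8$. The partial sums of $\phi$ are thus bounded in $C^{2,\varpi}$, and so $\phi\in C^{2,\varpi}$.\qed

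\section{Appendix}

\subsection{Proof of Lemma \ref{jackson}}\label{appJ}

Choose a kernel $\mathcal K$ of integral $1$ whose Fourier transform is real, even, smooth, compactly supported, and constant near $0$. Then $\mathcal K$ is entire, and it decays faster than any power on the strip $|\im x|\le2$. Let $S_r$ be convolution with $r^{-m}\mathcal K(\cdot/r)$, so that
\[
S_rf(x)=\int\mathcal K\big(\mathrm{i}r^{-1}\im x-y\big)\,f(\re x+ry)\dd y.
\]
This operator fixes polynomials and commutes with derivatives.

Let $P$ be the second order Taylor polynomial of $f$ at $\re x$. If $\varpi(0+)>0$, take the first order polynomial instead. Since $\varpi(r|y|)\le(1+|y|)\varpi(r)$, at the point $\re x+ry$ we have
\[
|f-P|\le Cr^2\varpi(r)(1+|y|)^3,\qquad|D^2(f-P)|\le C\varpi(r)(1+|y|).
\]
For $|\im x|\le2r$ it follows that
\[
|S_rf(x)-P(x)|\le Cr^2\varpi(r),\qquad|D^2S_rf(x)-D^2P|\le C\varpi(r).
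\]
Comparing two values of $r$ gives \eqref{J1} and \eqref{J2}. Taking $x$ real gives the uniform convergence.\qed

\subsection{Proof of Lemma \ref{jensen}}\label{appA}

Extend $F$ to a quadratic form $\tilde F$ on $V\otimes\R^4$. A subscript $V$ denotes orthogonal projection onto $V$. Let $\eta\in V$ and $b\in\R^4$, and suppose that $b_V=\tau\eta$ with $\tau\ne0$. Then $\eta\otimes b$ is the restriction of $\tau^{-1}b\otimes b$, so $\tilde F(\eta\otimes b)\ge0$. By continuity, this also holds for $\tau=0$. For general $b$, remove from $b_V$ its component orthogonal to $\eta$. This gives
\[
\tilde F(\eta\otimes b)\ge-C|\eta|\,|b|\,|\eta\wedge b_V|.
\]
Apply this to the real and imaginary parts of the Fourier transform of a field $Z\in C_c^\infty(\R^4,\R^4)$. Plancherel's theorem yields
\begin{equation}\label{garding}
\int\tilde F(D_VZ)\ge-C\|D_VZ\|_2\,\|\operatorname{curl}_VZ_V\|_2.
\end{equation}
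By the Cauchy--Schwarz inequality, the same bound holds for a $q$-tuple of fields, with the same constant.

For $y,y'$ in the support of $\mu$, put $z=U(\cdot-y)-U(\cdot-y')$ and $Z=\psi Dz$. Since $|Dz|\le CK\rho$ and $|D^2z|\le CK$,
\[
\|D_VZ-\psi D_VDz\|_2+\|\operatorname{curl}_VZ_V\|_2\le CK\kappa\rho,\qquad\|D_VZ\|_2\le CK.
\]
Thus \eqref{garding} gives $\int\psi^2F(D^2z)\ge-CK^2\kappa\rho$. Now integrate the variance identity
\[
\mu*F(D^2U)-F(D^2(\mu*U))=\tfrac12\iint F(D^2z)\dd\mu(y)\dd\mu(y')
\]
against $\psi^2$. Replacing $\mu*F(D^2U)$ by $F(D^2U)$ changes the integral by at most $CK^2\rho\|D_V(\psi^2)\|_1\le CK^2\kappa\rho$. The lemma follows.\qed

\end{document}
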